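\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}
\def\Lv{\mathcal{L}}
\def\Dn{\mathcal{D}}

\begin{document}
\sloppy

\title{Levi-flat filling of two-spheres with arbitrary complex points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract. Let $(M,J)$ be a compact tame almost complex four-manifold without exceptional spheres, whose boundary is Levi convex and contains no holomorphic discs. We prove that every smooth two-sphere in $\partial M$ bounds a Levi-flat hypersurface of class $C^1$ foliated by holomorphic discs. Nothing is assumed about the complex points and the sphere is not perturbed. If $\partial M$ is strictly Levi convex at the non-elliptic complex points, the hypersurface is unique and its closure is a three-ball.

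\bigskip
R\'esum\'e. Soit $(M,J)$ une vari\'et\'e presque complexe compacte de dimension quatre, domin\'ee par une forme symplectique, sans sph\`ere exceptionnelle, \`a bord Levi convexe et sans disque holomorphe au bord. Toute 2-sph\`ere lisse de $\partial M$ borde une hypersurface Levi-plate de classe $C^1$, quels que soient ses points complexes.

\section{Introduction}

This paper removes all hypotheses on complex points from the filling theorem of H.Gaussier and A.Sukhov \cite{gs2}. The data are of class $C^\infty$ throughout.

\begin{theorem}\label{main}
Let $(M,J)$ be a compact almost complex manifold of real dimension $4$ with boundary, tamed by a symplectic form $\omega$. Suppose that
\begin{itemize}
\item[(i)] $M$ contains no embedded $J$-holomorphic sphere of self-intersection $-1$;
\item[(ii)] $\partial M$ is Levi convex and contains no non-constant $J$-holomorphic disc.
\end{itemize}
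Let $S\subset\partial M$ be any embedded $2$-sphere and let $\Sigma$ be its set of complex points. Then there is a connected hypersurface $\Gamma$, closed in $M\setminus\Sigma$ and of class $C^1$ up to its boundary $\Gamma\cap\partial M=S\setminus\Sigma$, with the following properties.
\begin{itemize}
\item[(a)] $\Gamma$ is transverse to $\partial M$, and $\overline\Gamma\cap\partial M=S$.
\item[(b)] $\Gamma\setminus S$ is foliated by properly embedded $J$-holomorphic discs of area at most $\int_S|\omega|$. Each disc is smooth up to an open subset of full measure of the unit circle, and the resulting boundary arcs foliate $S\setminus\Sigma$.
\item[(c)] $\Gamma$ is of class $C^\infty$ near every disc whose closure avoids $\Sigma$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{unique}
Suppose in addition that
\begin{itemize}
\item[(iii)] $\partial M$ is strictly Levi convex at every non-elliptic point of $\Sigma$.
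\end{itemize}
Then the following holds.
\begin{itemize}
\item[(a)] Every proper $J$-holomorphic map from a connected open Riemann surface to $M\setminus\partial M$ with cluster set in $S$ has one of these discs as its image. In particular $\Gamma$ is unique.
\item[(b)] $\overline\Gamma$ is homeomorphic to the closed $3$-ball.
\item[(c)] An elliptic point lies in the closure of no disc, and a hyperbolic point lies in the closure of at most two.
\end{itemize}
\end{theorem}

In \cite{gs2} each complex point is elliptic or good hyperbolic. Near a point of the second kind $J$ is integrable, $\partial M$ is strictly Levi convex and $S$ is a quadric with a special Bishop invariant. Moreover the sphere is perturbed, and $M$ contains no holomorphic spheres at all. The last section of \cite{gs2} asks whether goodness and integrability can be dispensed with. Theorem \ref{main} answers both questions. It also allows $\Sigma$ to be infinite and the Levi form to vanish there to any order. Neither (i) nor (ii) can be omitted, and $C^1$ cannot be replaced by $C^\infty$. We do not know whether Theorem \ref{unique} holds without (iii). Examples and a comparison with earlier work are given in the last section.

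We first fill generic spheres in strictly Levi convex boundaries. For this we cancel hyperbolic points instead of gluing discs at them, so the main theorem of \cite{gs2} is not used. The general case follows by approximation. The key step is a conformally invariant estimate for infinitesimal deformations of discs (Section \ref{sec-jacobi}). It requires no information about the discs near $\Sigma$ beyond their area.

\section{Discs attached to a sphere}

We assume (i) and (ii) from now on, and extend $J$ slightly beyond $\partial M$. Put $M^\circ=M\setminus\partial M$ and $S_*=S\setminus\Sigma$. By (ii), $S_*$ is dense in $S$. Lengths and areas refer to the metric defined by $\omega$ and $J$. We write $d^c\phi=-d\phi\circ J$ and $\Lv\phi(X)=dd^c\phi(X,JX)$. The upper half of $r\D$ is denoted by $\D_r^+$.

Let $H$ be the complex tangent bundle of $\partial M$. The integral curves of $TS\cap H$ in $S_*$ are the {\it characteristics}. They are the orbits of a vector field on $S$ with zero set $\Sigma$. Elliptic and hyperbolic points are its non-degenerate zeros of index $1$ and $-1$. The interior theory of $J$-holomorphic curves (mean value inequality, monotonicity, bubbling, similarity principle, positivity of intersections, adjunction) is used as in \cite{ms}.

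\subsection{A defining function.}

\begin{lemma}\label{rho}
$M$ has a defining function $\rho$ such that $\{\rho=-\eps\}$ is strictly Levi convex for all small $\eps>0$.
\end{lemma}

\proof Let $\rho_0$ be a defining function and let $\ell\geq0$ be the value of $\Lv\rho_0$ on unit vectors of $H$. Call a compact set $F\subset\{\ell=0\}$ {\it admissible} if some smooth function $\psi$ satisfies $\Lv\psi|_H>0$ on $F$. Suppose that $\{\ell=0\}$ is not admissible. The inequality is an open condition, so Zorn's lemma gives a minimal non-admissible compact set $F$.

Let $\phi$ be smooth, zero at $x\in F$ and negative on $F\setminus\{x\}$. We claim that $d\phi$ vanishes on $H_x$. Otherwise put $\chi(t)=e^{-1/(t+\delta)}$ for $t>-\delta$ and $\chi(t)=0$ for $t\leq-\delta$. For small $\delta$ the ratio $\chi''/\chi'$ is large on $(-\delta,0]$, so $\Lv(\chi\circ\phi)|_H>0$ on $F\cap\{\phi>-\delta\}$. This form vanishes on the rest of $F$, which is admissible by minimality, say with function $\psi_0$. Then $\psi_0+K\chi\circ\phi$ with $K$ large shows that $F$ is admissible. This proves the claim.

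By Bony's theorem \cite{bo}, a closed set is invariant under a smooth vector field annihilated by all its exterior normals. Hence $F$ contains an orbit of $H$. By \cite{su} this orbit is an integral surface of $H$ or an open set, and in the second case $H$ is integrable on it. Both cases contradict (ii).

Thus some $\psi$ satisfies $\Lv\psi|_H>0$ on $\{\ell=0\}$. Extend $\ell\geq0$ to $M$ and put $N^2=d\rho_0(X)^2+d\rho_0(JX)^2$. For unit vectors $X$ near $\partial M$ we have
$$\Lv\psi(X)\geq c-C\ell-CN^2,\qquad \Lv\rho_0(X)\geq\ell-C|\rho_0|-CN.$$
The second inequality gives
$$\Lv(-\log|\rho_0|)(X)\geq \frac{\ell}{|\rho_0|}+\frac{N^2}{2\rho_0^2}-C'.$$
So for large $K$ the function $-\log|\rho_0|+K\psi$ is strictly plurisubharmonic near $\partial M$. Take $\rho=e^{-K\psi}\rho_0$. Q.E.D.

\medskip
The last step follows \cite{ds}. For related results see \cite{et,si}. Let $f$ be $J$-holomorphic with values in $M$ near $\partial M$, and put $h=-\rho\circ f$. Since the levels of $\rho$ are Levi convex,
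\begin{equation}\label{super}
\Delta h\leq C|df|\,|\nabla h|.
\end{equation}
By the strong maximum principle and (ii), no non-constant curve in $M$ touches $\partial M$ at an interior point of its domain.

\subsection{Totally real points.} Let a surface of finite area be proper over the complement of $S$. In Stokes' formula on this surface, $S$ contributes nothing if the $1$-form vanishes at the points of $S$. Indeed, cutting the form off at distance $\eps$ from $S$ produces an error bounded by a constant times the area within that distance. We use this repeatedly.

\begin{lemma}\label{real}
Let $p\in S_*$. There are $r_0,c>0$ such that the following holds for non-constant $J$-holomorphic maps $u$ to $M^\circ$ of finite area.
\begin{itemize}
\item[(a)] Let $x\in B(p,r_0)$ lie in the closure of the image, and let $r\leq r_0$. If $u$ is proper over $B(x,r)\setminus S$, its area in $B(x,r)$ is at least $cr^2$.
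\item[(b)] Let $u$ be defined on $\D_1^+$, with cluster values along $(-1,1)$ in $S$ and area $A<c$. If $u(\D^+_{1/2})$ meets $B(p,r_0/2)$, its diameter is $O(A^{1/2})$. Moreover $u$ is smooth on the closure of $\D^+_{1/4}$, with uniform bounds on all derivatives.
\end{itemize}
The constants are uniform under $C^\infty$-small changes of $S$ near $p$.
\end{lemma}

\proof Put $\lambda=d^c\dist(\cdot,S)^2$. Near $p$ the form $d\lambda$ tames $J$, and $|\lambda|\leq C\dist(\cdot,S)$. Let $A(r)$ be the area in $B(x,r)$. For almost every $r$ the curve cut out by $\partial B(x,r)$ has length at most $CA'(r)$. Its components are closed or end on $S$, so the integral of $\lambda$ over a component of length $l$ is $O(l^2)$. Stokes' formula gives $A\leq C(A')^2$, and (a) follows.

In (b), some half-circle of radius $s\in(1/2,1)$ has an image of length $O(A^{1/2})$. By (a), $u(\D_s^+)\cap B(p,r_0)$ lies within distance $O(A^{1/2})$ of this image. Connectedness gives the diameter bound. On smaller half-discs the same bound gives continuity up to the real axis. Smoothness and the estimates are then the boundary regularity theorem for continuous $W^{1,2}$ discs of small diameter with totally real boundary values, see \cite{is} and \cite[Appendix B]{ms}. Q.E.D.

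\subsection{Almost every boundary value is totally real.} An {\it attached disc} is a $J$-holomorphic map $f:\D\to M^\circ$ of finite area such that $\dist(f(\zeta),S)\to0$ as $|\zeta|\to1$. Let $I_f$ be the set of points of $\partial\D$ at which $f$ has a cluster value in $S_*$. By Lemma \ref{real}, $I_f$ is open and $f$ is smooth on $\D\cup I_f$.

\begin{lemma}\label{ae}
The set $I_f$ has full measure in $\partial\D$, and $f^*d^c\rho$ is positive along it. In particular, the boundaries of all attached discs cross the characteristics transversally and in the same direction.
\end{lemma}

\proof Use a half-plane coordinate $\zeta=x+iy=re^{i\vartheta}$ centered at a boundary point. The area measure is finite and does not charge the boundary. So for almost every choice of the center the area of $f|_{\D_r^+}$ is $o(r)$. Fix such a point. The mean value inequality gives $|df|=o(r^{1/2})/y$. Consider
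$$\beta=y+r^{6/5}\left(\cos\tfrac65(\vartheta-\tfrac\pi2)+\tfrac1{10}\right).$$
Near $0$ the set $\{\beta\geq0\}$ lies in $\{y\geq cr^{6/5}\}$, where $|df|=O(r^{-7/10})$. Since $\Delta\beta$ is a positive multiple of $r^{-4/5}$, we have $\Delta\beta>C|df||\nabla\beta|$ there. By (\ref{super}), $\eps\beta-h$ has no positive local maximum near $0$. For small $\eps$ it is non-positive on the boundary of a small half-disc. Hence
\begin{equation}\label{hopf}
h(iy)\geq\eps y.
\end{equation}
This applies at every point of $I_f$ and proves the positivity assertion.

The gradient bound shows that $f(iy)$ is within $o(y^{1/2})$ of a point $q\in S$. It remains to exclude $q\in\Sigma$. In that case there is a smooth function $G:M\to\C$, vanishing on $S$, with $\Im G=-\rho$ and $dG_q$ complex linear. Let $\gamma$ be $G\circ f$ times a cut-off function equal to $1$ near $0$. Then $|\bar\partial\gamma|\leq C\dist(f,q)|df|$ near $0$. Poincar\'e's inequality gives $\int_{\D^+_r}\dist(f,q)^2=o(r^3)$. Thus $\int_{\D_r^+}|\bar\partial\gamma|=o(r^2)$, and $\bar\partial\gamma\to0$ non-tangentially. As $\gamma$ vanishes on $\R$,
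$$\gamma(iy)=-\frac1\pi\int_{\Im\zeta>0}\frac{\bar\partial\gamma(\zeta)}{\zeta-iy}\left(\frac{2iy}{\zeta+iy}\right)^2dA(\zeta).$$
The half-disc $\D^+_{2y}$ contributes $o(y)$. A dyadic half-annulus of radius $r\geq2y$ contributes $o(1)y^2/r$ as $r\to0$. So $\gamma(iy)=o(y)$, contrary to (\ref{hopf}). Q.E.D.

\section{Chains of discs}

\subsection{Definition and first properties.} A limit of discs may break into infinitely many discs at $\Sigma$. The following notion is stable under such limits.

\begin{definition}\label{chain}
A {\it chain} on $S$ is a smooth $J$-holomorphic surface $T$ of finite area (possibly empty), closed in $M\setminus\Sigma$, with boundary $T\cap\partial M\subset S_*$, such that:
\begin{itemize}
\item[(1)] every component is the image of $\D\cup I_f$ under an attached disc $f$ which embeds this set;
\item[(2)] for one of the orientations of $S$ there is an integrable $\theta:S\to\mathbb Z$, equal to $0$ or $1$ on $S_*$, such that the current $[T]-\theta[S]$ is closed and homologous to zero over $\R$.
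\end{itemize}
The {\it mass} of $T$ is the mass of this current. Components of chains are called {\it leaves}. A leaf is {\it regular} if its closure avoids $\Sigma$.
\end{definition}

Condition (2) has three consequences.
\begin{itemize}
\item[(C1)] A characteristic meets $T$ at most once. Indeed $\theta$ is locally constant on $S_*\setminus T$ and jumps by one across $\partial T$. By Lemma \ref{ae} all jumps along a characteristic have the same sign.
\item[(C2)] If $\Sigma$ has zero area, then $\int_T\omega\leq\int_S|\omega|$.
\item[(C3)] If $Y$ is a locally finite $2$-cycle in $M^\circ$ whose closure avoids $S$, then $T\cdot Y=0$. Indeed $Y$ is dual to a class in $H^2(M,S)$, and $[T]=0$ in $H_2(M,S;\R)$.
\end{itemize}

Fix a vector field $V$ on $M$ which is tangent to $\partial M$ and nowhere tangent to $S$. Let $\Phi_\eps$ be its flow. The normal bundle of a leaf $L$ carries the linearized Cauchy--Riemann operator $\Dn$, which is $\R$-linear. A {\it Jacobi field} is a solution of $\Dn\xi=0$ with boundary values in the real line bundle $TS/T\partial L$.

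\begin{lemma}\label{regular}
The Jacobi fields of a regular leaf $L$ are the real multiples of one nowhere vanishing field. The attached discs $C^\infty$-close to $L$ are leaves. They form a smooth one-parameter family foliating a smooth hypersurface, and their boundaries fill a neighborhood of $\partial L$ in $S$.
\end{lemma}

\proof Along $\partial L$ we have $V\notin TS+TL$. Hence the Maslov index of the normal bundle is $2L\cdot\Phi_\eps L$. If $T\supset L$ is a chain, this equals $2T\cdot\Phi_\eps L=0$. On a line bundle over the disc with Maslov index $0$, every Cauchy--Riemann operator is onto and its kernel is spanned by a nowhere vanishing section \cite{hls}. The implicit function theorem gives the family. Replacing $L$ in $T$ by a nearby member gives a chain. Q.E.D.

\subsection{Compactness.} Let $M_k=\{\rho\leq-\eps_k\}$, where $\eps_k\geq0$ and $\eps_k\to0$. Let $B$ be either $\Sigma$ or the union of $\Sigma$ and an embedded compact arc in $S$ tangent to $H$. Spheres $S_k\subset\partial M_k$ {\it converge to $S$ off $B$} if they are the images of embeddings of $S$ which tend to the inclusion uniformly, and in $C^\infty_{loc}(S\setminus B)$.

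\begin{proposition}\label{compact}
Let $S_k$ converge to $S$ off $B$, and let $T_k$ be chains on $S_k$ of bounded mass. A subsequence converges to a chain $T$ on $S$, smoothly and with multiplicity one on compact subsets of $M\setminus B$. Every leaf of $T$ has a parametrization $f$ which is the $C^\infty_{loc}$ limit on $(\D\cup I_f)\setminus f^{-1}(B)$ of parametrizations of leaves of $T_k$.
\end{proposition}

\proof {\it Step 1: limit discs.} Let $f_k$ parametrize leaves of $T_k$. A subsequence converges in $\D$ to a map $f$ with finitely many trees of bubble spheres. The functions $\dist(f_k,S_k)$ are bounded in $W_0^{1,2}(\D)$, so $\dist(f,S)\in W_0^{1,2}(\D)$. By Hardy's inequality $\dist(f,S)/(1-|\zeta|)$ is square integrable. The oscillation of $f$ on hyperbolic unit balls tends to zero at $\partial\D$, hence so does $\dist(f,S)$.

Recall that curves cannot touch $\partial M$. So either $f$ is a constant in $S$ and there are no bubbles, or $f$ is an attached disc and the bubbles lie in $M^\circ$. The second case occurs whenever $f_k(0)$ tends to a point outside $S$, and we consider only this case below. Call two such sequences {\it independent} if the images of any compact subset of $\D$ under them are disjoint for large $k$.

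{\it Step 2: boundary arcs.} We may assume that the area measures of $f_k$ converge on $\overline\D$. By Lemma \ref{real}, $f_k\to f$ smoothly near each point of $I_f\setminus f^{-1}(B)$ which is not an atom of the limit measure. Suppose that two boundary arcs, of one limit disc or of two independent ones, pass through the same point of $S_*$. By Lemma \ref{ae} both cross all nearby characteristics. Choose a short characteristic segment outside $B$ which they cross at points of smooth convergence. Then a characteristic of $S_k$ meets $T_k$ twice, contrary to (C1). So $f$ is injective on $I_f$, and independent limits have disjoint boundary arcs.

The proper map $f$ is a finite branched covering of an irreducible curve. It is an embedding near each point of $I_f$, and no other point of $\partial\D$ has the same cluster value. So the covering has degree one.

{\it Step 3: there are no bubbles.} Let $Y=\sum m_iY_i$ be the sum of the bubbles, with distinct simple spheres $Y_i$. By (C3) and positivity of intersections, $T_k\cap Y_i=\emptyset$. For generic $r$ close to $1$, the boundary of $Z=f(r\overline\D)$ avoids $Y$ and the singular points of $f(\D)$. The embedded discs $f_k(r\overline\D)$ converge to $Z+Y$, so $(Z+Y)\cdot Y_i=0$. Use one normal framing along the boundary and subtract the adjunction formula for $Z$ from the one for $f_k(r\overline\D)$. With $\delta\geq0$ denoting the singularity count, we get
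$$0=2\delta(Z)+2Z\cdot Y+Y\cdot Y-c_1(Y)=2\delta(Z)+Z\cdot Y-c_1(Y).$$
If $Y\neq0$, then $Z\cdot Y>0$ and some $Y_i$ has $c_1(Y_i)\geq1$. Since $Z\cup Y$ is connected, $(Z+Y)\cdot Y_i=0$ gives $Y_i\cdot Y_i<0$. But $Y_i\cdot Y_i=c_1(Y_i)-2+2\delta(Y_i)$. Hence $Y_i$ is embedded with self-intersection $-1$, contrary to (i).

Therefore $Y=0$ and $\delta(Z)=0$, so $f$ is an embedding. Independent limits have different images by Step 2. They are disjoint, since an intersection would persist for large $k$.

{\it Step 4: convergence.} A limit disc through a point at distance at least $d>0$ from $S$ has area at least $c(d)>0$. A diagonal process therefore gives pairwise independent sequences $f_k^i\to f^i$ with the following property. For each compact $K\subset M\setminus S$ there is $r<1$ such that finitely many of the sets $f^i_k(r\D)$ cover $T_k\cap K$ for all large $k$. (Points left uncovered would give a further independent sequence.) Put $T=\bigcup f^i(\D\cup I_{f^i})$. By monotonicity and Lemma \ref{real}(a) this union is locally finite in $M\setminus\Sigma$. So $T$ is a closed submanifold there, and $T_k\to T$ smoothly off $S$.

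No area is lost at a point $p\in S\setminus B$. Indeed, let $\chi$ be a cut-off function near $p$ and put $\lambda_k=d^c\dist(\cdot,S_k)^2$. These forms are uniformly small near $S$, so
$$\int_{T_k}\chi\,d\lambda_k=-\int_{T_k}d\chi\wedge\lambda_k\longrightarrow-\int_Td\chi\wedge\lambda=\int_T\chi\,d\lambda .$$
Suppose that $p=f^i(\zeta)$ and that $f^i_k$ does not converge uniformly near $\zeta$. Along a subsequence there are half-discs shrinking to $\zeta$ whose images have diameter bounded below, while the images of their circular sides tend to $p$. By Lemma \ref{real}(a) they carry a definite area near $p$, in addition to the area converging to that of $T$. This is impossible. For the same reason no other part of $T_k$ accumulates at a point of $S\setminus B$. Lemma \ref{real}(b) now gives smooth convergence.

{\it Step 5: the homology class.} Fix the orientation by passing to a subsequence. By the Federer--Fleming compactness theorem we may assume that $[T_k]-\theta_k[S_k]$ converges to an integral cycle, which is homologous to zero over $\R$. It equals $[T]$ off $S$, so it has the form $[T]-\theta[S]$. On $S\setminus B$ the function $\theta$ is the weak limit of $\theta_k$, hence equals $0$ or $1$. Finally $B\setminus\Sigma$ has zero area. Q.E.D.

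\section{Approaching complex points}

\subsection{Fibred coordinates.}\label{coord} We use coordinates of the kind employed in \cite{cst}. The Nijenhuis--Woolf theorem gives small $J$-holomorphic discs $w\mapsto u_p(w)$, with $u_p(0)=p$, depending smoothly on $p\in S$ near $\Sigma$. We choose them so that at $w=0$ the real direction is parallel to $V$ and the imaginary direction points into $M$. They are the fibres of a tubular neighborhood of an open set $S'$, where $\Sigma\subset S'\subsetneq S$. Identifying $TS'$ with the normal bundle of the fibres makes $S'$ a planar Riemann surface. Let $z$ embed it in $\C$.

In the coordinates $(z,w)$ we have $S=\{w=0\}$, and $-\rho$ is a positive multiple of $\Im w$ up to $O(|w|^2)$. The $(1,0)$-forms are spanned by $dz+\mu\,d\bar z$ and $dw-b\,d\bar z$, where $\mu,b$ are smooth and $\mu(z,0)=0$. The set $\Sigma$ is given by $b(z,0)=0$. A graph $w=g(z)$ is $J$-holomorphic if and only if
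\begin{equation}\label{graph-eq}
g_{\bar z}=\mu(z,g)g_z+b(z,g).
\end{equation}
From now on $V$ is chosen {\it tangent to the levels of $\rho$ near $\partial M$, and tangent to the fibres near $\Sigma$}.

Let $q\in\Sigma$ be the origin, and let $b^0=b_1z+b_2\bar z$ be the linear part of $b(z,0)$. A solution of (\ref{graph-eq}) tangent to $S$ at $q$ has $g_{z\bar z}(0)=b_1$. So $\partial M$ is strictly Levi convex at $q$ if and only if $\Im b_1<0$. We then call $q$ a {\it strict} point. Near a strict point $\Sigma$ lies in a smooth curve, and every chain satisfies
\begin{equation}\label{wedge}
|w|\leq C\Im w.
\end{equation}
To see this, take a smooth $\chi\geq0$ which vanishes near $q$ and exceeds $|w|$ on the boundary of a small ball. For suitable $K,C$ the functions $\pm\Re w+C(\rho+K\rho^2)-\chi$ are plurisubharmonic in the ball, and the maximum principle applies. The estimate is uniform under smooth perturbations of $S$ and $\partial M$.

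At a strict point put
$$\nu=-b_1/|b_1|,\quad Q=|b_1||z|^2-\Re(b_2\bar z^2/\nu),\quad v=\Im w,\quad s=\Im(w/\nu).$$
Then $\Im\nu>0$ and $b^0=-\nu Q_{\bar z}$. The point is hyperbolic exactly when $Q$ takes both signs.

\subsection{Chains are graphs near a strict point.} A {\it blow-up} of a chain is a limit in $\{w\neq0\}$ of its images under $(z,w)\mapsto(z/r,w/r^2)$, along a sequence $r\to0$.

\begin{lemma}\label{graph}
Let $T$ be a chain and let $q\in\overline T$ be strict. In a box $\{|z|<r_0,\ |w|<R\}$ the set $T\cap M^\circ$ is the graph of a function $g$ on an open set $D$, with $|g|\leq C|z|^2$. Every sequence $r\to0$ has a subsequence giving a blow-up. Each blow-up is a union of graphs $w=\nu(t-Q(z))$ over components of $\{Q<t\}$, with $t\leq0$.
\end{lemma}

\proof {\it Step 1: the degree.} The chain contains no open piece of a fibre, since its continuation would violate (\ref{wedge}). So we can choose the box with $\overline T$ disjoint from the side $|w|=R$. Let $n(z)$ count the points of $T\cap M^\circ$ in the box over $z$, with multiplicity. The projection of the cycle $[T]-\theta[S]$ is a constant multiple of the disc. Hence $n$ takes almost everywhere at most two values, and they are consecutive. By positivity of intersections $n$ is lower semicontinuous, so it is bounded. Shrinking the box, we arrange that $n(0)=0$. Let $m(r)$ be the supremum of $|w|$ on the part of $T$ over $|z|\leq r$. Then $m(r)\to0$.

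{\it Step 2: scaling.} Let $r_j,m_j\to0$ satisfy $r_j^2/m_j\to\kappa\in\{0,1\}$ and $m(tr_j)\leq Ct^2m_j$ for $1\leq t<r_0/r_j$. Let $T_j$ be the image of $T$ under $(z/r_j,w/m_j)$. The rescaled structures converge smoothly to the integrable structure with holomorphic coordinates $z$ and $w/\nu+\kappa Q(z)$.

Since $n$ is bounded, $\int_{T_j}|dz|^2$ is locally bounded. For a cut-off function $\chi(z)$, Stokes' formula for $\chi^2\Re w\,d\Im w$ and the Cauchy--Schwarz inequality then bound $\int_{T_j}\chi^2|dw|^2$. So a subsequence converges in $\{w\neq0\}$ to a closed positive rectifiable $(1,1)$-current. By King's theorem \cite{ki} its support $X$ is a complex curve or is empty. By monotonicity the supports converge too. The curve $X$ satisfies (\ref{wedge}) and contains no fibre. It avoids $\{z=0\}$, because an intersection would persist on $T_j$.

Let $\Theta_j(z)$ be the sum of the values of $w$ on $T_j$ over $z$, and let $n_j(z)$ be their number. The product of the two $(1,0)$-forms vanishes on $T_j$. Therefore Stokes' formula for $\chi w\,dz$ gives
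\begin{equation}\label{trace}
\int_\C\left(\chi_{\bar z}\Theta_j+\kappa\chi n_jb^0\right)dA\longrightarrow0 .
\end{equation}

{\it Step 3: growth.} Suppose that $m(r)/r^2$ is unbounded. Choose $r_j$ where this ratio tends to infinity and is at least half its supremum on $[r_j,r_0)$. Take $m_j=m(r_j)$, so that $\kappa=0$. By (\ref{trace}) a weak limit $\Theta$ of $\Theta_j$ is entire, and $\Im\Theta\geq0$. Since $X$ avoids $\{z=0\}$, we have $\Theta(0)=0$. Thus $\Theta\equiv0$. But $X$ has a point with $|w|=1$, and $\Im\Theta_j$ is bounded below by a positive constant near its projection. This contradiction gives $m(r)\leq Cr^2$.

{\it Step 4: blow-ups.} Now take $m_j=r_j^2$. On $X$ we have $v\leq C|z|^2$, and $|s|\leq Av$ for some $A$. The functions $s$ and $v+(\Im\nu)Q$ are pluriharmonic and $\Delta Q>0$. Hence
$$\pm s-A(1-\eps)v-2CA\eps|z-z_0|^2$$
is plurisubharmonic for a small $\eps$ independent of $A$ and $z_0$. It is non-positive where $w=0$, and on $X$ for large $|z|$. The maximum principle gives $|s|\leq A(1-\eps)v$ on $X$. Iterating, we find $s=0$. So the holomorphic function $w/\nu+Q$ is a real constant $t$ on each component of $X$. As $X$ avoids $\{z=0\}$, we have $t\leq0$.

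Finally take $\chi\geq0$ supported in a small disc where $Q>0$. There $\Theta_j\to0$, and $b^0$ is close to a non-zero constant. By (\ref{trace}), $n_j$ vanishes on a set of positive measure for large $j$. By Step 1, $n\leq1$. Q.E.D.

\medskip
Extended by zero, $g$ is continuous and lies in $W^{1,2}$. It satisfies (\ref{graph-eq}) with $b$ replaced by $1_Db$. Since $\mu$ is small, the $L^p$ theory of the Beltrami operator \cite{aim} gives $g\in W^{1,4}_{loc}$.

\subsection{Intersections of leaves.}

\begin{proposition}\label{disjoint}
Let $T$ be a chain and let $L$ be a leaf not contained in $T$. If all points of $K=\overline T\cap\overline L\cap\Sigma$ are strict, then $T\cap L=\emptyset$.
\end{proposition}

\proof By (C3), $T\cdot\Phi_\eps L+T\cdot\Phi_{-\eps}L=0$. For small $\eps$ this sum splits into local contributions from $\overline T\cap\overline L$. An interior intersection is isolated and contributes positively.

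The same is true at a point $p\in S_*$ (compare \cite{ye}). Choose coordinates near $p$ with $S=\R^2$, with characteristics $z=\mathrm{const}$, with $T=\{w=0,\ \Im z\geq0\}$ and with $J$ standard along $T$. Let $(z(\zeta),w(\zeta))$ parametrize $L$ on a half-disc. By Lemma \ref{ae}, $z'(0)>0$, so $\Im z\geq0$ and $|\bar\partial w|\leq C|w|$. Reflection and the similarity principle give $w=a\zeta^m+o(|\zeta|^m)$ with $a\neq0$ and $m\geq1$. Modulo $T_pS$ the vector $V$ is a non-zero multiple of $\partial/\partial\Im w$. So the contribution counts the solutions of $w=\pm i\eps$ in the half-disc, and it equals $m$.

Near $K$ we return to fibred coordinates. By Lemma \ref{graph}, over a neighborhood of $K$ and for $|w|$ below a fixed bound, $T$ and $L$ are graphs of $g$ and $g'$ over $D$ and $D'$. Both functions vanish on $K$. Let $O$ be the $r$-neighborhood of $K$ in $S$, with $r$ small. Choose $r$ so that none of the countably many points of $T\cap L$ lies over $\partial O$. On $P=D\cap D'\cap O$ the function $F=g-g'$ satisfies
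$$F_{\bar z}-\mu(z,g)F_z=aF,\qquad |a|\leq C(1+|\nabla g'|)\in L^4 .$$
Extend the coefficients by zero outside $P$ and solve $\phi_{\bar z}-\mu\phi_z=a$ with $\sup_P|\phi|\leq C\|a\|_{L^4(P)}$, see \cite{aim}. As $K$ has zero area, $\phi$ is uniformly small for small $r$. The function $F_0=e^{-\phi}F$ is quasiregular on $P$.

Over $\partial O$ the modulus of $F$ is bounded below on $\overline P$. On the rest of $\partial P$ one of $g,g'$ vanishes, so $|F|\leq C|\Im F|$ by (\ref{wedge}). The contribution of $O$ is therefore the sum of the degrees of $F|_P$ at two small real values of opposite signs. These are also the degrees of $F_0$, hence non-negative.

All contributions must vanish. So $T$ and $L$ can meet only over $O$, and $r$ is arbitrarily small. Q.E.D.

\medskip
We record that the two degrees of $F_0$ are zero.

\begin{lemma}\label{elliptic}
The closure of a chain contains no elliptic point. Under {\rm(iii)}, any two leaves are equal or disjoint.
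\end{lemma}

\proof An elliptic point $q$ generates a one-parameter family of disjoint embedded Bishop discs in $M$. They shrink to $q$, and their boundaries foliate a punctured neighborhood $N$ of $q$ in $S$, see \cite[Section 4]{gs1}. Each small Bishop disc is a chain. By Proposition \ref{disjoint} with $K=\emptyset$, a leaf meeting $N$ is a Bishop disc. By (C1) a chain contains at most one of them. Any other leaf has a connected cluster set which avoids $N$ and meets $S_*$, so it avoids $q$. By monotonicity only finitely many such leaves of a chain come near $q$. This proves the first assertion. The second now follows from Proposition \ref{disjoint}. Q.E.D.

\subsection{Hyperbolic points.} The next statement extends the uniqueness principle of \cite{bk} and \cite[Section 2]{gs2} to arbitrary hyperbolic points and structures.

\begin{lemma}\label{hyperbolic}
Under {\rm(iii)}, at most two leaves contain a given hyperbolic point $q$ in their closure.
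\end{lemma}

\proof For the limit structure of the blow-ups, $S$ is totally real at every $z_0\neq0$. So $|w|^2-c|z-z_0|^2$ is plurisubharmonic near $(z_0,0)$ for a small $c>0$ and all nearby structures. By the maximum principle, if the projections of the dilated curves accumulate at $z_0$, then $z_0$ lies in the closure of the projection of the blow-up.

Hence near $0$ the projection of a chain avoids the line on which $Q/|z|^2$ is maximal. A leaf $L$ with $q\in\overline L$ accumulates at $q$ over one of the two complementary half-planes. Being connected, it has points there over every small circle. A blow-up has at most one component over this half-plane, because $n\leq1$. By the preceding paragraph there is one, and it has $t=0$. Thus the domain of $L$ contains, near $0$, any closed subsector $\Omega$ of the corresponding component of $\{Q<0\}$, apart from the vertex.

Suppose that distinct leaves $L,L'$ do this in the same half-plane. By Lemma \ref{graph} they do not lie in a common chain. Fix $\eps>0$. For $\eps'\ll\eps$ and $|z_0|=1$ the functions
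$$\pm s-\eps v+\eps'(|w|^2-|z-z_0|^2)$$
are strictly plurisubharmonic for the limit structure, on a bounded region containing the dilated chains over $|z|\leq2$. They are non-positive on $S$. At small scales they are also non-positive on the dilated chains over $|z|=2$, by (\ref{wedge}) and because $s\to0$ there. Hence $|s|\leq\eps v$ near $q$ on both chains.

Apply the proof of Proposition \ref{disjoint} to $L'$ and a chain containing $L$. On the part of $P$ near $q$, the small boundary values of $F_0$ lie in a double sector of angle $O(\eps)$ about $\R\nu$. The two degrees vanish, so $F_0$ takes no small value outside this double sector. It has no zeros. Thus, on $\Omega$ near $0$, $\log F_0$ is quasiregular with values in a horizontal strip of width $O(\eps)$. By the Schwarz lemma for quasiregular maps, it varies by $O(\eps)$ on each dyadic segment of the axis of $\Omega$. So $|F_0|\geq c|z|^{C\eps}$ on the axis, with $C$ independent of $\eps$. This contradicts $F=O(|z|^2)$. Q.E.D.

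\section{Elimination of hyperbolic points}

\begin{proposition}\label{generic}
Suppose that $\partial M$ is strictly Levi convex and that all complex points of $S$ are elliptic or hyperbolic. Then every point of $S_*$ lies on a chain.
\end{proposition}

\proof By (C2) and Proposition \ref{compact}, the points lying on chains form a closed subset of $S_*$. For the same reason, the conclusion passes from $S_k$ to $S$ when such spheres $S_k$ have bounded area and converge to $S$ off $B$.

We argue by induction on the number of hyperbolic points. If there are none, all leaves are regular by Lemma \ref{elliptic}. Our subset is then open by Lemma \ref{regular}, and it contains the boundaries of Bishop discs. So it is all of $S_*$.

Let $q$ be hyperbolic. The contact structure $H$ is weakly filled by $M$, so it is tight \cite{el,et}. In particular no sphere in $\partial M$ has a closed characteristic. After a $C^\infty$-small perturbation the characteristic flow is Morse--Smale \cite[Section 4.6]{ge}. Orient $S$ so that the divergence at $q$ is positive. A stable separatrix of $q$ then comes from a source $q'$. At both points the orientations of $S$ and $H$ agree.

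{\it Step 1: a radial source.} In Darboux coordinates at $q'$ the contact form is $dt+x\,dy-y\,dx$, and $S=\{t=P(x,y)\}$ with $P=O(r^2)$. Replace $P$ by $\chi P$, where $0\leq\chi\leq1$, $\chi=0$ near $0$, $\chi=1$ for $r\geq\delta$ and $r|\nabla\chi|\leq\delta$. No new zero appears, since the determinant $1+\chi^2\det\operatorname{Hess}P(0)$ is bounded below by a positive constant. By the Poincar\'e--Bendixson theorem the separatrix still comes from $q'$. These spheres tend to $S$ in $C^1$ and off $\Sigma$. So we may assume that the flow is radial near $q'$.

{\it Step 2: cancellation.} This is Giroux's elimination lemma \cite{gi}, which we reprove with an area bound. Prolong the separatrix slightly beyond $q$ and $q'$ to a smooth arc $\gamma\subset S$ tangent to $H$. Along $\gamma$ the cooriented planes $TS$ and $H$ are never opposite. Hence there are coordinates with $S=\{t=0\}$, $\gamma\subset\{y=t=0\}$ and $H=\ker(dt+a\,dx+b\,dy)$. The characteristic field is $b\,\partial_x-a\,\partial_y$. On $\gamma$ we have $a=0$, and the contact condition reads
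$$a_y-b_x-a_tb<0 .$$
We may suppose that $b<0$ between $q$ and $q'$ and $b>0$ beyond them. At both points the transverse eigenvalue $-a_y$ is positive. Substituting $e^{\phi(x)}y$ for $y$ replaces $a_y$ by $e^\phi(a_y+b\phi')$. Taking $\phi'=-Kb$ with $K$ large, we get $a_y<0$ on all of $\gamma$.

Let $m$ be smooth and convex, with $m(b)=\delta-b$ for $b\leq0$ and $m(b)=0$ for $b\geq2\delta$. Put $k(x)=m(b(x,0,0))$. Then $b+k>0$ on $\gamma$, and $k$ vanishes near the ends. Up to $O(\delta)$, the function $a_y+k'+a_tk$ is a convex combination of $a_y$ and $a_y-b_x-a_tb$. So it is negative for small $\delta$.

Take a cut-off function $0\leq\chi\leq1$ supported in $[-1,1]$, with $\chi(0)=1$. Let $S_j$ be the graph $t=k(x)\,y\,\chi(jy)$. On $S_j$ the coefficient of $dx$ in the contact form is
$$y\,\bigl(a_y+\chi(jy)(k'+a_tk)+O(y)\bigr).$$
For large $j$ it is non-zero when $0<|y|\leq1/j$. For $y=0$ the coefficient of $dy$ is $b+k>0$. Thus $q$ and $q'$ have disappeared and no complex point has been created. The spheres $S_j$ have bounded slope and converge to $S$ off $\Sigma\cup\gamma$. The induction hypothesis applies to them. Q.E.D.

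\section{Jacobi fields}\label{sec-jacobi}

We return to an arbitrary sphere $S$, assuming only (i) and (ii). Let $S_k\subset\partial M_k$ converge smoothly to $S$. Let $T_k\to T$ as in Proposition \ref{compact}, with $B=\Sigma$. Consider regular leaves $L_k\subset T_k$, with arbitrary parametrizations $f_k$ and non-zero Jacobi fields $\xi_k$.

\subsection{A comparison section.} Let $\sigma_k$ and $\sigma$ be the sections of the normal bundles of $T_k$ and $T$ defined by $V$. There is a closed neighborhood $W$ of $S$ in which, for large $k$,
\begin{equation}\label{key}
|\Dn\sigma_k|\leq C|df_k|\,|\sigma_k| .
\end{equation}
Indeed, up to a constant factor, $\Dn\sigma_k$ is the normal component of $J_V\circ df_k\circ i$, where $J_V$ is the Lie derivative of $J$ along $V$. Near $\Sigma$ the flow of $V$ preserves the fibres, which are $J$-holomorphic. So $J_V$ preserves their tangent lines $\C V$. The angle between $\C V$ and the tangent line of $T_k$ is comparable to $|\sigma_k|$, and (\ref{key}) follows there. Near the rest of $S$, smooth convergence gives $|\sigma_k|\geq c>0$.

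Next we correct $\sigma_k$ away from $S$. Only finitely many leaves $f^1,\dots,f^l$ of $T$ leave the interior of $W$. Choose $r<1$ such that every $f^i$ maps $\{|\zeta|\geq r\}$ into that interior and $\sigma\neq0$ on $|\zeta|=r$. This is possible because $\sigma$ satisfies (\ref{key}) and is non-zero on $I_{f^i}$, so its zeros in an outer annulus are isolated. For large $k$, the part of $T_k$ outside the discs $f^i_k(r\D)$ lies in $W$.

Let $n_i$ be the winding number of $\sigma$ on the $i$-th circle, in a trivialization over the disc. On $f^i_k(r\D)$ replace $\sigma_k$ by $\zeta^{n_i}e_k^i$. Here $e^i_k$ are nowhere vanishing sections, converging smoothly to a nowhere vanishing section, chosen to give the same values on the circle. We keep the notation $\sigma_k$. Now (\ref{key}) holds almost everywhere on $T_k$, and the poles of $\sigma_k$ have total order at most $n=\sum|n_i|$.

\begin{lemma}\label{factor}
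On $\D$ we have
$$\sigma_k/\xi_k=e^{\phi_k+\Lambda_k}P_k/P_k' .$$
Here $\phi_k$ is real on $\partial\D$, is bounded in $W^{1,2}$ and satisfies $|\bar\partial\phi_k|\leq C|df_k|$. The function $\Lambda_k$ is holomorphic with $|\Im\Lambda_k|\leq C$, and $P_k,P'_k$ are Blaschke products of degree at most $n$.
\end{lemma}

\proof Put $F_k=\sigma_k/\xi_k$. The antilinear part of $\Dn$ is given by the Nijenhuis tensor and is $O(|df_k|)$. So (\ref{key}) and $\Dn\xi_k=0$ give $\bar\partial F_k=a_kF_k$ with $|a_k|\leq C|df_k|$. The area bound shows that $a_k$ is bounded in $L^2$. Solve $\bar\partial\phi_k=a_k$ with $\phi_k$ real on $\partial\D$ and $\int\Re\phi_k=0$. The Jacobian of $\phi_k$ has integral zero, so $\|\nabla\phi_k\|_2=2\|a_k\|_2$.

The function $\Psi_k=e^{-\phi_k}F_k$ is meromorphic with at most $n$ poles. It is continuous near $\partial\D$ and never real on $\partial\D$, since $V\notin TS_k+TL_k$. So it has as many zeros as poles. Remove both by Blaschke products. What remains is $e^{\Lambda_k}$, where $\Im\Lambda_k$ oscillates by at most $\pi+4\pi n$ on $\partial\D$, hence on $\D$. Q.E.D.

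\subsection{Limits of Jacobi fields.}

\begin{lemma}\label{harnack}
Suppose that $f_k$ converges to a parametrization $f$ of a leaf of $T$. After multiplication by real constants, a subsequence of $\xi_k$ converges in $C^\infty_{loc}(\D\cup I_f)$ to a nowhere vanishing Jacobi field $\xi$. Near $\partial\D$,
\begin{equation}\label{limit}
\sigma/\xi=e^{\phi+\Lambda}P/P',
\end{equation}
where $\phi\in W^{1,2}$ has real trace, $\Lambda$ is holomorphic with bounded imaginary part, and $P,P'$ are finite Blaschke products.
\end{lemma}

\proof Normalize by $\Re\Lambda_k(0)=0$. Along a subsequence $\Lambda_k,P_k,P_k'$ converge locally uniformly in $\D$. The derivatives $\bar\partial\phi_k$ are locally bounded on $\D\cup I_f$. By reflection, we may assume that $\phi_k$ converges locally uniformly there, and weakly in $W^{1,2}$. Hence $\xi_k$ has a non-zero limit outside a discrete subset of $\D$.

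Near any point of $\D\cup I_f$ write $\xi_k=e^{u_k}e_k$, where $e_k$ is a convergent frame tangent to $S_k$ along the boundary. Then $\bar\partial u_k$ is bounded. At an interior point, the bounds on a surrounding circle therefore extend inside. Near a point of $I_f$ we have $|\sigma_k|\geq c$, so Lemma \ref{factor} bounds the oscillation of $\Im u_k$. Moreover $\Im u_k$ is constant on the boundary arc. By reflection $u_k$ is locally bounded. Elliptic estimates give smooth convergence. Q.E.D.

\begin{lemma}\label{linear}
Let $\xi,\xi'$ be two such limits on the same leaf, possibly from different sequences. If $\tau=\xi'/\xi$ has a logarithm which is real on all of $I_f$, then $\tau$ is constant.
\end{lemma}

\proof Let $\phi,\phi'$ be the functions in (\ref{limit}). On an annulus $r<|\zeta|<1$ the function $\log\tau-\phi+\phi'$ is holomorphic with bounded imaginary part. This imaginary part vanishes on $I_f$, hence almost everywhere on $\partial\D$ by Lemma \ref{ae}. So the function extends across $\partial\D$ by reflection, and $\log\tau\in W^{1,2}(\D)$.

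We conclude with the similarity principle at the critical exponent, as in \cite{bbc}. Normalize by $\tau(\zeta_0)=1$ at some $\zeta_0\in I_f$. The equations for $\xi$ and $\xi'$ give
$$|\bar\partial\tau|\leq C|df|\,|\Im\tau|\leq C|df|\,|\tau-1|.$$
As before, $\tau-1=e^\psi\Theta$, where $\Theta$ is holomorphic and $\psi\in W^{1,2}$ is continuous and real along $I_f$. Exponentials of $W^{1,2}$ functions are uniformly bounded in $L^p$ on the circles $|\zeta|=r\geq1/2$, for every finite $p$ (see \cite{bbc}). Thus $\Theta$ belongs to the Hardy space $H^2$. It is real almost everywhere on $\partial\D$, so it is constant, and $\Theta(\zeta_0)=0$. Q.E.D.

\section{Filling spheres}

\subsection{Proof of Theorem \ref{main}.} Take $\eps_k>0$ tending to $0$. Choose spheres $S_k\subset\partial M_k$ with only elliptic and hyperbolic points, converging smoothly to $S$. By Lemma \ref{rho}, Proposition \ref{generic} and Lemma \ref{elliptic}, each totally real point of $S_k$ lies on exactly one leaf. By Proposition \ref{compact} this leaf depends continuously on the point, in $C^\infty_{loc}$. By Lemma \ref{hyperbolic} all but finitely many leaves of $S_k$ are regular. By (C2) the masses of all chains are uniformly bounded. A {\it limit leaf} is a leaf of a limit of chains on a subsequence of the $S_k$.

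{\it Step 1: a Lipschitz estimate.} Let $L$ be a limit leaf with parametrization $f$, and work along the corresponding subsequence. By Lemma \ref{ae} there is a point $\zeta_0\in I_f$. Let $K$ be a compact connected neighborhood of $\zeta_0$ in $\D\cup I_f$, as large as we wish. Choose coordinates $(\zeta,w)$ near $f(K)$ in which
$$L=\{w=0\},\qquad S=\{|\zeta|=1,\ w\in\R\},$$
and the characteristics are given by $\zeta=\mathrm{const}$. Choose convergent coordinates in which $S_k$ and its characteristics have the same form. Let $L_k(t)$ be the leaf through $(\zeta_0,t)$. By (C1) different $t$ give different leaves.

For large $k$ the leaf $L_k(0)$ contains a graph over $K$ which tends to zero. Consider the largest interval around $0$ on which $L_k(t)$ contains a graph $g_k(\cdot,t)$ through $(\zeta_0,t)$ with $C^1(K)$ norm at most a small fixed $\eta$. For regular leaves, $\partial_tg_k$ represents the Jacobi field equal to $1$ at $\zeta_0$. Any sequence of these graphs with $k\to\infty$ has a subsequence converging into one limit leaf. So Lemma \ref{harnack} gives, for all large $k$,
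$$\|\partial_tg_k(\cdot,t)\|_{C^1(K)}\leq C,\qquad|\partial_tg_k|\geq c>0 .$$
Only finitely many $t$ are excluded, and $g_k$ is continuous in $t$. Hence $g_k$ is uniformly Lipschitz in $t$, and our interval contains a fixed $(-\delta,\delta)$.

{\it Step 2: the set $\Gamma$.} Take a dense sequence $(p_i)$ in $S_*$. Pass to a subsequence so that, for each $i$, chains through points of $S_k$ tending to $p_i$ converge. Let $L$ be any limit leaf through a point $p\in S_*$. By Step 1, the limits just chosen converge to $L$ near $p$ when $p_i\to p$. Hence exactly one limit leaf passes through $p$, and it is a limit along the whole sequence. Every limit leaf meets $S_*$. So distinct limit leaves are disjoint, by positivity of intersections. Their union $\Gamma$ is closed in $M\setminus\Sigma$ by Proposition \ref{compact}. The functions $g_k$ converge to a function $g$, whose graphs $g(\cdot,t)$ lie in distinct limit leaves.

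{\it Step 3: $g$ is of class $C^1$.} We claim that if $t_k\to t$ and $L_k(t_k)$ is regular, then $\partial_tg_k(\cdot,t_k)$ has a limit depending only on $t$. Changing $L$, we may take $t=0$. Let $\xi,\xi'$ be two subsequential limits given by Lemma \ref{harnack}.

Let $\zeta_1\in I_f$, and enlarge $K$ to contain an arc from $\zeta_0$ to $\zeta_1$. For small $t<t'$ the function $g_k(\cdot,t')-g_k(\cdot,t)$ has no zeros and is real at the ends of the arc. The variation of its argument along the arc is therefore independent of $t,t'$, and it equals that of $\partial_tg_k$. It is also independent of large $k$, because $g(\cdot,t')-g(\cdot,t)$ has no zeros. So the logarithm of $\xi'/\xi$ vanishing at $\zeta_0$ is real at $\zeta_1$. By Lemma \ref{linear}, $\xi=\xi'$.

The claim implies that $\partial_tg_k$ converges locally uniformly, on the regular values, to a continuous function without zeros. Thus $g$ is $C^1$ with $\partial_tg\neq0$, and its graphs sweep out a $C^1$ hypersurface with boundary in $S$.

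This hypersurface is all of $\Gamma$ near a point $x$ in the relative interior of $f(K)$. Indeed, let $x_k\to x$ lie on chains of $S_k$. Any limit of these chains contains $L$. So for large $k$ the leaf through $x_k$ contains a small graph over $K$ through $x_k$, which is one of the $g_k(\cdot,t)$.

{\it Step 4: conclusion.} Assertions (a) and (b) follow from Lemma \ref{ae}, the density of $S_*$ and (C2) for $S_k$. Assertion (c) follows from Lemma \ref{regular}, taking $K=\overline\D$.

Suppose that $\Gamma$ has two distinct components $\Gamma_1,\Gamma_2$. They contain points $p_1,p_2\in S_*$. In a simply connected neighborhood of $S$ take a loop in $\partial M$ which crosses $S$ only at $p_1$ and $p_2$, and push it slightly into $M^\circ$. It is contractible in $M^\circ$ and meets the closed hypersurface $\Gamma_1\cap M^\circ$ once, transversally. This is impossible, so $\Gamma$ is connected. Q.E.D.

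\subsection{Proof of Theorem \ref{unique}.} By Lemma \ref{elliptic}, $\Gamma$ is the union of all chains on $S$. Part (c) is given by Lemmas \ref{elliptic} and \ref{hyperbolic}.

{\it Uniqueness.} For $|\eps|\leq\eps_0$, with $\eps_0$ small, the spheres $\Phi_\eps S$ satisfy (iii). Let $\Gamma^\eps$ be the interiors of their fillings. They are pairwise disjoint by (C3). Their leaves depend continuously on $\eps$ and on the boundary point, by (C2), Proposition \ref{compact} and Lemma \ref{elliptic}. By invariance of domain, $U=\bigcup_{|\eps|<\eps_0}\Gamma^\eps$ is open. By Proposition \ref{compact} its frontier in $M^\circ$ lies in $\Gamma^{\eps_0}\cup\Gamma^{-\eps_0}$. Hence $U$ contains all points of $M^\circ$ near $S$.

A curve as in (a) meets $U$, and by (C3) it avoids $\Gamma^\eps$ for $\eps\neq0$. So it lies in $\Gamma$. It is tangent to the leaves, and by properness its image is the interior of one leaf.

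{\it The field $V$ is transverse to $\Gamma$ near a strict point $q$.} Suppose not. By Step 3 above, along a subsequence there are regular leaves $L_k$ and interior points $x_k\in L_k$ tending to $q$, at which $\arg(\sigma_k/\xi_k)\to0$ modulo $\pi$. Let chains $T_k\supset L_k$ converge to $T$.

By Lemmas \ref{graph} and \ref{elliptic}, near $S$ the field $V$ is nowhere tangent to $T$, and $T$ is disjoint there from $\Phi_\eps T$ for small $\eps\neq0$. Let $L^i$ be the leaf parametrized by $f^i$ in Section \ref{sec-jacobi}. For $r$ close to $1$ we get
$$n_i=L^i\cdot\Phi_\eps L^i=T\cdot\Phi_\eps L^i=0 .$$
Parametrize $L_k$ with $f_k(0)=x_k$. Then Lemma \ref{factor} gives $\sigma_k/\xi_k=e^{\phi_k+\Lambda_k}$.

The non-strict points of $\Sigma$ are elliptic and finite in number. The chain $T$ avoids small balls around them, so the connected leaves $L_k$ stay away from them. Along $\partial L_k$ the angle between $\sigma_k$ and the line $\R\xi_k$ is therefore bounded below. Near strict points this follows from (\ref{wedge}) for $S_k$, and elsewhere from smooth convergence. After a change of sign, $\delta\leq\Im\Lambda_k\leq\pi-\delta$ on $\partial\D$, hence on $\D$.

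By Step 1 of Proposition \ref{compact}, $f_k\to q$ locally uniformly. So $\bar\partial\phi_k\to0$ locally uniformly. A subsequence of $\Im\phi_k$ then converges locally uniformly to a harmonic function in $W^{1,2}_0$, that is, to zero. This contradicts the choice of $x_k$.

{\it The ball.} Near a strict point take coordinates $(z,s,h)$ with $V=\partial_s$, $h=-\rho$ and $S=\{s=h=0\}$. For small $h>0$ the projection of $\Gamma$ to the $(z,h)$-space is a proper local diffeomorphism. It has one sheet, as one sees near a point of $S_*$. So $\overline\Gamma$ is locally a continuous graph over $\{h\geq0\}$.

Near an elliptic point, $\overline\Gamma$ is the cone formed by the Bishop discs. Indeed, if other leaves accumulated at that point, it would lie in the closure of a limit chain. Thus $\overline\Gamma$ is a compact topological $3$-manifold with boundary $S$.

A loop in its interior is homotopic to a succession of arcs in leaves and short arcs $t\mapsto(\zeta,g(\zeta,t))$. Moving $\zeta$ to $\zeta_0$ puts the short arcs in $S$. The other arcs can then be pushed, inside their discs, into a collar of $S$. So $\overline\Gamma$ is simply connected. By Perelman's solution of the Poincar\'e conjecture \cite{mt} it is a ball. Q.E.D.

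\section{Concluding remarks}

{\bf 0.} Spheres with two elliptic points were filled by E.Bedford and B.Gaveau \cite{bg} in $\C^2$, and in almost complex manifolds in \cite{gr,ye,gs1}. For strictly pseudoconvex boundaries in $\C^2$, hyperbolic points were treated by E.Bedford and W.Klingenberg \cite{bk} and by N.Kruzhilin \cite{kr}. The latter allows any finite set of elliptic and hyperbolic points. N.Shcherbina \cite{sh} and E.Chirka and N.Shcherbina \cite{cs} need no genericity, but consider graphs in $\C^2$ lying in a translation invariant strictly pseudoconvex boundary.

The generic, strictly Levi convex case for almost complex manifolds was announced by Y.Eliashberg \cite{el}. The theorems of R.Hind \cite{hi} and of \cite{gs2} concern generic spheres, require $J$ to be integrable near the hyperbolic points, and perturb the sphere. Hind admits discs in $\partial M$, a situation which we do not treat.

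{\bf 1.} Condition (i) cannot be omitted. Blow up the origin in the unit ball of $\C^2$ and take $S=\partial M\cap\{\Im w=0\}$. The attached discs cover the proper transforms of the slices $w=t\in\R$. These accumulate on the whole exceptional sphere but contain only one of its points.

Discs in the boundary cannot be allowed either. If $M=\overline\D\times\C P^1$ and $S=\{1\}\times\C P^1$, there are no attached discs. The need for Levi convexity is shown in \cite{el,fm}.

{\bf 2.} The theorem of \cite{gs2} asserts smoothness for a perturbed sphere. The filling of a given sphere need not be $C^\infty$, even in $\C^2$ with non-degenerate complex points. Let
$$M=\{|z^2-1|^2+|z|^2+|w|^2\leq2\},\qquad S=\partial M\cap\{\Im w=\eta(z)\},$$
where $\eta\geq0$ is small, supported near $z=1$, and $\eta(1)>0$. The slice $w=1$ consists of two lobes meeting at the hyperbolic point $(0,1)$. For $t\geq1$ the left lobes of the slices $w=t$ are leaves, by Theorem \ref{unique}. Suppose that $\Gamma$ is $C^\infty$ near $(-1/2,1)$. Then it contains points $(-1/2,1-\tau+iv_\tau)$ with $v_\tau=O(\tau^N)$ for every $N$ as $\tau\downarrow0$.

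Take a convergent sequence of chains through these points. Along the left lobe and in the box of Lemma \ref{graph} they are graphs $g_\tau$, since their degree in the box takes two consecutive values, one of which is $0$. The functions $g_\tau$ are uniformly H\"older of exponent $1/2$: in the box, their extensions by the function with graph $S$ have bounded $\bar\partial$-derivative. By the maximum principle $\Im g_\tau\geq0$.

For a small $x_0>0$, cover $[-1/2,x_0]$ by $O(\log(1/\tau))$ discs with real centers $x$ and radii $c(|x|+\sqrt\tau)$, each center lying in the inner half of the previous disc. Over these discs the line $w=1-\tau$ is at distance at least $c'\tau$ from $\partial M$. Suppose that $|g_\tau-1+\tau|\leq\tau^6$ at a center. Consider the largest concentric subdisc on which $g_\tau$ is defined. The Borel--Carath\'eodory inequality gives $g_\tau=1-\tau+O(\tau^2)$ up to distance $\tau^4$ from its edge, and the H\"older bound gives the same up to the edge. So $g_\tau$ is defined on the whole disc, and $|g_\tau-1+\tau|$ grows by a bounded factor at the next center. The total growth is a fixed power of $1/\tau$, so the induction reaches $x_0$. Hence the limit chain contains the right lobe of $w=1$. This is absurd, since that lobe is not attached to $S$.

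{\bf 3.} Without (iii) we have proved neither that $\Gamma$ is unique nor that it is a ball. The estimate (\ref{wedge}) and Lemma \ref{graph} are not available at a complex point where the Levi form vanishes. We leave open whether Theorem \ref{unique}(a),(b) hold under (i) and (ii) alone.

\end{document}
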